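\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\op}{\operatorname}
\newcommand{\mc}[1]{{\mathcal #1}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{The strong Viterbo conjecture for 4d convex bodies with cyclic symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that all normalized symplectic capacities agree on every convex body in $\C^2$ which is invariant under multiplication by $e^{2\pi i/k}$ for some $k\ge 4$. In particular, these bodies satisfy Viterbo's inequality. No smoothness or pinching is assumed. The case $k=4$ answers a question of Chaidez and Tanny. The main ingredient is a non-perturbative criterion for an area-preserving disk map to be generated by a Hamiltonian which, up to an arbitrarily small error, has one sign.
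\end{abstract}

\section{Introduction and main results}

The subject of this paper is how much symmetry a convex body in $\R^4$ needs in order for its shortest Reeb orbit to determine its Gromov width.

\subsection{Review of Viterbo's conjecture}

Give $\C^n$ the standard symplectic form $\omega$ and its primitive $\lambda_0=\frac12\sum_j(x_j\,dy_j-y_j\,dx_j)$. Our sign convention is that a Hamiltonian $H$ generates the vector field $i\nabla H$. Write
\[
B(r)=\{z\in\C^2\mid \pi|z|^2\le r\},\qquad Z(r)=\{z\in\C^2\mid \pi|z_1|^2\le r\}.
\]
The {\bf Gromov width\/} $c_{\op{Gr}}(X)$ of $X\subset\C^2$ is the supremum of those $r$ for which $B(r)$ embeds symplectically in $X$. The {\bf cylindrical capacity\/} $c_Z(X)$ is the infimum of those $r$ for which $X$ embeds symplectically in $Z(r)$. Every normalized symplectic capacity lies between these two.

A {\bf convex body\/} is a compact convex set with nonempty interior. We call it {\bf uniformly convex\/} if its boundary is smooth with positive definite second fundamental form. If $X$ is uniformly convex and $0\in\op{int}(X)$, then $\lambda_0$ restricts to a contact form on $\partial X$. A {\bf systole\/} is a closed Reeb orbit of least action, and this action is the Ekeland-Hofer-Zehnder capacity $c_{\op{EHZ}}(X)$. All of these capacities are Hausdorff continuous on convex bodies.

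The {\bf strong Viterbo conjecture\/} predicted that all normalized capacities coincide on convex bodies. In dimension four, its conclusion implies {\bf Viterbo's inequality\/}
\begin{equation}
\label{eqn:viterbo}
c_{\op{EHZ}}(X)^2\le 2\op{vol}(X).
\end{equation}
Chaidez and Hutchings \cite{ch} tested \eqref{eqn:viterbo} on polytopes and found new cases of equality. Haim-Kislev and Ostrover \cite{ho} later showed that \eqref{eqn:viterbo} fails for a Lagrangian product of two pentagons, and asked what survives under symmetry assumptions.

In dimension four only the Gromov width is at issue, because of the following theorem. Recall that a {\bf disk-like global surface of section\/} is an embedded closed disk, bounded by a closed Reeb orbit, whose interior is transverse to the Reeb flow and is met by every other trajectory in both time directions. Its boundary is unknotted and has self-linking number $-1$.

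\begin{theorem}[Abbondandolo-Edtmair-Kang \cite{aek}, using \cite{edtmair}]
\label{thm:aek}
Every systole of a uniformly convex body in $\R^4$ bounds a disk-like global surface of section. Moreover $c_Z(X)=c_{\op{EHZ}}(X)$ for every convex body $X\subset\R^4$.
\end{theorem}

The equality $c_{\op{Gr}}=c_{\op{EHZ}}$ is known for convex bodies invariant under all unit complex scalars \cite{ghr}, for smooth bodies close to the ball \cite{edtmair,abe}, and for Lagrangian products of centrally symmetric bodies \cite{openai,tz}. Finite symmetry groups were recently studied by Chaidez and Tanny \cite{ct}. They proved \eqref{eqn:viterbo} for bodies invariant under the quaternion group of order eight, which contains multiplication by $i$. For bodies invariant only under $i$, they proved \eqref{eqn:viterbo} up to a factor less than $3/2$, and reduced the sharp inequality to a conjecture in Finsler geometry. They also asked whether $c_{\op{Gr}}=c_{\op{EHZ}}$ under the symmetry of the full quaternion group.

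\subsection{Convex bodies with cyclic symmetry}

\begin{theorem}
\label{thm:main}
(proved in \S\ref{sec:embedding})
Let $X\subset\C^2$ be a convex body such that $e^{2\pi i/k}X=X$ for some integer $k\ge 4$. Then
\[
c_{\op{Gr}}(X)=c_{\op{EHZ}}(X)=c_Z(X).
\]
Consequently all normalized symplectic capacities agree on $X$.
\end{theorem}

Taking $k=4$ answers the question of Chaidez and Tanny, using only half of the symmetry. It also removes the conjectural hypothesis from their volume inequality:

\begin{corollary}
\label{cor:volume}
(proved in \S\ref{sec:embedding})
Every $X$ as in Theorem~\ref{thm:main} satisfies \eqref{eqn:viterbo}. If $X$ is also uniformly convex, then equality holds if and only if $X$ is symplectomorphic to a ball.
\end{corollary}

For example, the $24$-cell in \cite[\S2.4]{ch} is invariant under $i$ and gives equality in \eqref{eqn:viterbo}. By Theorem~\ref{thm:main}, a single symplectic ball can fill all but an arbitrarily small part of its volume.

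\begin{remark}
Theorem~\ref{thm:main} is false for $k=1$ by \cite{ho}. We do not settle the two remaining cases, namely $k=3$ and the centrally symmetric case $k=2$. The step which requires $k\ge4$ is Lemma~\ref{lem:twist}(b).
\end{remark}

\subsection{Twisted disk maps}

Let $D\subset\C$ be a closed disk centered at $0$. Let $\{\psi_t\}_{t\in[0,1]}$ be an area-preserving isotopy of $D$, starting at the identity and equal to the identity near $\partial D$. The {\bf action\/} of $\psi=\psi_1$ is the function $\sigma:D\to\R$ which vanishes near $\partial D$ and satisfies
\[
d\sigma=\psi^*\lambda_0-\lambda_0.
\]
Its values at fixed points do not change if we use another primitive of $\omega$.

\begin{definition}
\label{def:twisted}
A smooth family $e_t$ of nowhere vanishing vector fields is {\bf positively twisted\/} by an isotopy if the following holds. Whenever $V(t)$ solves the linearized equation along a trajectory $z(t)$, and $V(t_0)=e_{t_0}(z(t_0))$, we have
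\[
\frac{d}{dt}\Big|_{t=t_0}\omega\big(e_t(z(t)),V(t)\big)>0.
\]
\end{definition}

In other words, vectors carried by the flow cross the direction $e_t$ transversely and counterclockwise. This property is invariant under time-dependent area-preserving changes of coordinates.

\begin{theorem}
\label{thm:disk}
(proved in \S\ref{sec:disk})
Let $\psi_t$ be as above, and suppose that:
\begin{itemize}
\item[\emph{(i)}] There is a positively twisted family $e_t$ on $D$ such that $e_1=-e_0$, and $e_t=e^{-\pi it}$ near $\partial D$.
\item[\emph{(ii)}] Every fixed point of $\psi$ has nonnegative action.
\end{itemize}
Then there is a closed disk $D'\subset\op{int}(D)$, centered at $0$, such that for every $\epsilon>0$, the map $\psi$ is the time one map of a smooth Hamiltonian $G\le\epsilon$ with compact support in $(0,1)\times D'$.
\end{theorem}

Roughly, (i) says that the linearized flow never turns clockwise by as much as half a turn per iterate, on average. It may turn counterclockwise arbitrarily fast.

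The strategy of embedding a ball by finding a Hamiltonian of one sign for a return map is due to Edtmair \cite{edtmair}, building on \cite{abhs}. He treats maps which have a smooth generating function, such as those $C^1$ close to the identity. We replace the generating function by a family of least action functions. This idea comes from Ivanov's use of distance functions to compare areas of Finsler disks \cite{ivanov}. To verify (i), we use the quaternionic trivialization and the curvature identity of Hryniewicz and Salom\~ao, as presented in \cite[\S4]{ch}.

\subsection*{The rest of the paper}

In \S\ref{sec:disk} we prove Theorem~\ref{thm:disk}. In \S\ref{sec:reeb} we put a symmetric systole into a normal form, and construct a positively twisted vector field on its complement. In \S\ref{sec:embedding} we apply Theorem~\ref{thm:disk} to a return map and obtain the ball. The appendix collects the facts that we need from the calculus of variations.

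\section{Hamiltonians for twisted disk maps}
\label{sec:disk}

In this section we prove Theorem~\ref{thm:disk}. Write points of $\C$ as $w=p+iq$, so that $\omega=dp\wedge dq$ and Hamilton's equations are $\dot q=H_p$, $\dot p=-H_q$. Let $r$ be the radius of $D$. Choose $r_0<r$ such that $\psi_t=\op{id}$ and $e_t=e^{-\pi it}$ wherever $|w|\ge r_0$.

\subsection{Straightening the vector fields}

We first pass to a rotating frame. Set
\[
\phi_t=e^{\pi it}\psi_t,\qquad E_t(w)=e^{\pi it}e_t(e^{-\pi it}w).
\]
Then $\phi_1=-\psi$, the family $E_t$ is positively twisted by $\phi_t$, and $E_1(w)=E_0(-w)$. For $|w|\ge r_0$ we have $E_t=\partial_p$, and we extend $E_t$ to $\C$ by this formula.

\begin{lemma}
\label{lem:straighten}
There is a smooth family of symplectomorphisms
\[
\Xi_t=(P_t,Q_t):\C\longrightarrow(\R^2,dP\wedge dQ),\qquad t\in[0,1],
\]
such that:
\begin{itemize}
\item[\emph{(a)}] $\Xi_t$ sends $E_t$ to a positive multiple of $\partial_P$.
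\item[\emph{(b)}] $\Xi_1(w)=-\Xi_0(-w)$.
\item[\emph{(c)}] $\Xi_t(p+iq)=(p,q)$ when $|q|\ge r_0$. When $\pm p\ge r$, we have
\[
Q_t=g_t^\pm(q),\qquad P_t=\frac{p}{(g_t^\pm)'(q)}+b_t^\pm(q)
\]
for smooth functions $g_t^\pm$ and $b_t^\pm$ with $(g_t^\pm)'>0$.
\end{itemize}
\end{lemma}

\begin{proof}
We argue as in Smale \cite{smale}. Since $E_t$ has no zeroes, the Poincar\'e-Bendixson theorem shows that it has no bounded half-trajectory. So each trajectory arrives from the left along a horizontal ray at some height $q^-$, and leaves to the right along a horizontal ray at some height $q^+$. The map $q^-\mapsto q^+$ is a diffeomorphism of $\R$ which is the identity for $|q^-|\ge r_0$, so it is increasing. Define $Q_t=(q^-+q^+)/2$. This is a submersion whose level sets are the trajectories.

The vector field $(\partial_qQ_t)\partial_p-(\partial_pQ_t)\partial_q$ is a positive multiple of $E_t$. It is bounded, and hence complete. Let $P_t^\pm$ be the function which has derivative $1$ along this vector field and equals $\pm r$ on the line $p=\pm r$. Define $P_t=(P_t^-+P_t^+)/2$. Then $\Xi_t$ is a diffeomorphism with $dP_t\wedge dQ_t=\omega$, and (a) and (c) hold. Finally, $w\mapsto -w$ takes trajectories of $E_0$ to trajectories of $E_1$, exchanging left and right. Our definitions treat the two sides symmetrically, so (b) holds.
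\end{proof}

The isotopy $\phi_t$ is generated by a Hamiltonian $H_t$ on $D$ which equals $\pi|w|^2/2$ for $|w|\ge r_0$. Given a small $\vartheta>0$, extend it to $\C$ as a smooth function $h(|w|)$, where
\[
h''(s)>0\ \text{ and }\ 0<h'(s)<\pi s\ \text{ for }s>r,\qquad h'(s)=\vartheta s\ \text{ for large }s.
\]
This extends $\phi_t$ to $\C$. Since $h(|w|)$ has positive definite Hessian, $E_t$ is still positively twisted. Each circle outside $D$ is rotated by $\phi_1$ through an angle in $(0,\pi)$. Thus the solutions of $\phi_1(w)=-w$ are exactly the fixed points of $\psi$ in $D$.

Let $K(t,P,Q)$ be a Hamiltonian generating the isotopy $\Phi_t=\Xi_t\circ\phi_t\circ\Xi_0^{-1}$ of $\R^2$. By Lemma~\ref{lem:straighten}(b),
\begin{equation}
\label{eqn:Phi1}
\Phi_1=-\Xi_0\circ\psi\circ\Xi_0^{-1}\quad\text{on }\Xi_0(D).
\end{equation}

\begin{lemma}
\label{lem:tonelli}
If $\vartheta$ is sufficiently small, then there are constants $c,C>0$ such that
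\begin{equation}
\label{eqn:tonelli}
K_{PP}>0,\qquad cP^2-C\le K\le \tfrac12(P^2+Q^2)+C.
\end{equation}
\end{lemma}

\begin{proof}
If a solution of the linearized equation equals $\partial_P$ at some time, then the derivative of its $Q$ component at that time is $K_{PP}$. So the first inequality restates Definition~\ref{def:twisted}.

We have $K_t=H_t\circ\Xi_t^{-1}+N_t$, where $N_t$ generates $\Xi_t\circ\Xi_0^{-1}$. By Lemma~\ref{lem:straighten}(c), the function $N_t$ is locally constant for $|Q|\ge r_0$, and $\partial_PN_t=(\partial_tQ_t)\circ\Xi_t^{-1}$ is bounded. Thus $N_t=O(1+|P|)$. Also $1+|w|$ and $1+|\Xi_t(w)|$ are comparable, with constants independent of $\vartheta$. Since $H_t=\vartheta|w|^2/2+O(1)$, the other two inequalities follow.
\end{proof}

Fix such a $\vartheta$. Let $L(t,v,Q)$ be the Legendre transform of $K$ in $P$. The {\bf Lagrangian action\/} of a path $Q(t)$ is $\int L(t,\dot Q,Q)\,dt$. By Lemma~\ref{lem:tonelli}, the facts in Appendix~\ref{app} apply to it.

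\subsection{Antiperiodic paths}

For $w\in D$, write $(P_w(t),Q_w(t))=\Xi_t(\phi_t(w))$, and let $S(w)$ be the Lagrangian action of $Q_w$ on $[0,1]$. Put $\mu=\Xi_0^*(P\,dQ)$, which is a primitive of $\omega$. The first variation formula and \eqref{eqn:Phi1} give $dS=\psi^*\mu-\mu$. After adding a constant to $K$, we may assume that $S$ vanishes on the annulus
\[
\mc{C}=\{r_0<|w|<r\}.
\]
Then $S=\sigma$ at every fixed point of $\psi$.

\begin{lemma}
\label{lem:nonneg}
Every absolutely continuous path $Q:[0,1]\to\R$ with $Q(1)=-Q(0)$ has nonnegative Lagrangian action. For $w\in\mc{C}$, the path $Q_w$ satisfies this boundary condition and has Lagrangian action zero.
\end{lemma}

\begin{proof}
The second statement is our normalization. By Proposition~\ref{prop:facts}(a), the least action among such paths is attained by a trajectory of $\Phi_t$. Varying its endpoints shows that $P(1)=-P(0)$. So this trajectory is $(P_w,Q_w)$ for a fixed point $w$ of $\psi$. Its action is $\sigma(w)$, which is nonnegative by hypothesis (ii).
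\end{proof}

\subsection{A family of subsolutions}

For $0<t<1$ and $x,Q\in\R$, define
\begin{align*}
A(t,x,Q)&=\text{least action of a path on $[0,t]$ from $x$ to $Q$},\\
B(t,x,Q)&=\text{least action of a path on $[t,1]$ from $Q$ to $-x$}.
\end{align*}
Concatenating paths and using Lemma~\ref{lem:nonneg}, we obtain
\begin{equation}
\label{eqn:AB}
A+B\ge0.
\end{equation}
By Proposition~\ref{prop:facts}(c), the functions $u=A$ and $u=-B$ are locally Lipschitz and satisfy $u_t+K(t,u_Q,Q)=0$ almost everywhere.

\begin{lemma}
\label{lem:mixed}
For each compact subset of $(0,1)\times\R^2$ there is $\kappa>0$ such that $A_{xQ}\le-\kappa$ and $(-B)_{xQ}\le-\kappa$, as distributions, on a neighborhood of that subset.
\end{lemma}

\begin{proof}
Take minimizers from $x<x'$ at time $0$ to the same point $Q$ at time $t$. Let $P$ and $P'$ be their final momenta. The minimizers cannot meet before time $t$. Indeed, switching from one to the other at a meeting point would give a minimizer, and hence a trajectory of $\Phi_t$, forcing $x=x'$. So the first lies below the second, and its final velocity is at least as large. Since $K_{PP}>0$, we get $P\ge P'$.

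The momenta are locally bounded by Proposition~\ref{prop:facts}(b), and $\Phi_t^{-1}$ is locally Lipschitz. Hence $P-P'\ge\kappa(x'-x)$, with $\kappa>0$ locally uniform. Since $A_Q$ is the final momentum wherever $A$ is differentiable, this proves the claim for $A$.

Likewise, $-B_Q$ is the initial momentum of a minimizer from $Q$ to $-x$. Increasing $x$ lowers this minimizer, and the same argument applies.
\end{proof}

\begin{lemma}
\label{lem:collar}
The map $\Gamma(t,w)=(t,Q_w(0),Q_w(t))$ is an open embedding of $(0,1)\times\mc{C}$ into $(0,1)\times\R^2$. On its image, $A=-B$ is smooth, and
\[
-A_x(\Gamma(t,w))=P_w(0),\qquad A_Q(\Gamma(t,w))=P_w(t).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:nonneg}, each $Q_w$ with $w\in\mc{C}$ is a minimizer on all of $[0,1]$. By Jacobi's necessary condition, no time $t\in(0,1)$ is conjugate to $0$ along it. So $\Gamma$ is a local diffeomorphism. If $\Gamma(t,w)=\Gamma(t,w')$, then $Q_w$ and $Q_{w'}$ have the same endpoints, and switching between them at time $t$ gives a minimizer. Hence $w=w'$.

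The values of $A$ and $B$ at $\Gamma(t,w)$ are the actions of $Q_w$ on $[0,t]$ and on $[t,1]$. These depend smoothly on $(t,w)$ and sum to zero. The derivatives are given by Proposition~\ref{prop:facts}(c).
\end{proof}

For $M>0$ define
\[
U^M=\{(t,x,Q)\mid 0<t<1,\ |x|<M,\ |Q-x\cos\pi t|<M\sin\pi t\}.
\]
Each time slice $U^M_t$ is an open parallelogram. For $w\in\overline{\mc{C}}$, the smooth function $Q_w(t)-Q_w(0)\cos\pi t$ vanishes at $t=0$ and at $t=1$. So we can fix $M$ such that $U^M$ contains the image of $\Gamma$.

On $U^{M+1}$ we have $|Q-x|=O(t)$ and $|Q+x|=O(1-t)$. By Proposition~\ref{prop:facts}(d), there is $\delta\in(0,1/6)$ such that $A$ is smooth on $U^{M+1}\cap\{t<3\delta\}$ and $B$ is smooth on $U^{M+1}\cap\{t>1-3\delta\}$. Choose a smooth nondecreasing function $\chi(t)$ which equals $0$ for $t\le3\delta$ and $1$ for $t\ge1-3\delta$. Define
\[
f=(1-\chi)A-\chi B.
\]
Convexity of $K$ in $P$, together with \eqref{eqn:AB}, gives the key inequality
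\begin{equation}
\label{eqn:sub}
f_t+K(t,f_Q,Q)\le-\chi'(t)(A+B)\le0\quad\text{almost everywhere.}
\end{equation}

We now smooth $f$, by a standard device from weak KAM theory; compare \cite{cipp}. Fix $r_0<r_1<r_2<r$, and let
\[
\mc{C}'=\{r_1\le|w|\le r_2\},\qquad D'=\{|w|\le r_2\}.
\]

\begin{lemma}
\label{lem:smooth}
For every $\epsilon>0$ there is a smooth function $\tilde f$ on $U^M$ such that
\[
\tilde f_t+K(t,\tilde f_Q,Q)\le\epsilon,\qquad \tilde f_{xQ}<0,
\]
and such that $\tilde f=f$ for $t\notin(2\delta,1-2\delta)$ and near $\Gamma((0,1)\times\mc{C}')$.
\end{lemma}

\begin{proof}
Let $W$ be the compact set $\overline{U^M}\cap\{\delta\le t\le1-\delta\}$. Let $W_0\subset W$ consist of the points with $t\notin(2\delta,1-2\delta)$, together with $\Gamma([\delta,1-\delta]\times\mc{C}')$. Then $W_0$ is compact, and $f$ is smooth on an open set containing it. Choose a cutoff function $\beta$ with compact support in that open set and equal to $1$ near $W_0$. Let $f^\eta$ be the mollification of $f$ at scale $\eta$, and put $\tilde f=\beta f+(1-\beta)f^\eta$ on $W$.

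By \eqref{eqn:sub}, Jensen's inequality, and local uniform continuity of $K$, we have $f^\eta_t+K(t,f^\eta_Q,Q)\le o(1)$ uniformly on $W$ as $\eta\to0$. By Lemma~\ref{lem:mixed}, we have $f^\eta_{xQ}\le-\kappa$ on $W$. On the support of $\beta$, the function $\tilde f$ converges in $C^2$ to $f$, which satisfies \eqref{eqn:sub} and $f_{xQ}<0$ classically there. So both inequalities hold on $W$ when $\eta$ is small. Set $\tilde f=f$ on the rest of $U^M$.
\end{proof}

\subsection{The new Hamiltonian}

\begin{proof}[Proof of Theorem~\ref{thm:disk}.]
Since $U^M_t$ is convex and $\tilde f_{xQ}<0$, both
\[
(x,Q)\longmapsto(-\tilde f_x,x)\qquad\text{and}\qquad(x,Q)\longmapsto(\tilde f_Q,Q)
\]
are open embeddings of $U^M_t$ into $\R^2$. Let $\Theta_t$ be the symplectomorphism between their images which has generating function $\tilde f$, namely
\[
\Theta_t(-\tilde f_x,x)=(\tilde f_Q,Q).
\]
By Lemma~\ref{lem:collar}, its domain contains $\Xi_0(\mc{C}')$, and $\Theta_t=\Phi_t$ there. The domain is a simply connected open subset of the plane, so it contains all of $\Xi_0(D')$. We restrict $\Theta_t$ to this disk. Then $\Theta_t$ and $\Phi_t$ agree near the boundary of the disk, so they map it to the same set.

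For $t\le2\delta$ we have $\tilde f=A$, and for $t\ge1-2\delta$ we have $\tilde f=-B$. By Proposition~\ref{prop:facts}(c),
\[
\Theta_t=\Phi_t\ \text{ for }t\le2\delta,\qquad
\Theta_t=\Phi_t\circ\Phi_1^{-1}\circ(-\op{id})\ \text{ for }t\ge1-2\delta.
\]
Hence $\Theta_t$ extends smoothly to $t\in[0,1]$, with $\Theta_0=\op{id}$ and $\Theta_1=-\op{id}$.

By the Hamilton-Jacobi formula for a family of generating functions, $\Theta_t$ is generated by the Hamiltonian $\tilde K$ defined by $\tilde K(t,\tilde f_Q,Q)=-\tilde f_t$. By Lemma~\ref{lem:smooth} we have $K-\tilde K\le\epsilon$. Moreover $\tilde K=K$ on $\Phi_t(\Xi_0(\mc{C}'))$, and also for $t\notin(2\delta,1-2\delta)$.

The isotopy $\Xi_0^{-1}\circ\Theta_t^{-1}\circ\Phi_t\circ\Xi_0$ of $D'$ is generated by
\[
G_t=(K_t-\tilde K_t)\circ\Theta_t\circ\Xi_0\le\epsilon.
\]
By \eqref{eqn:Phi1}, it ends at $\psi$. Extending $G$ by zero to $D$ completes the proof.
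\end{proof}

\section{Reeb dynamics on symmetric convex bodies}
\label{sec:reeb}

From now on fix $k\ge4$ and put $\zeta=e^{2\pi i/k}$. The words ``invariant'' and ``equivariant'' refer to multiplication by $\zeta$, which generates a free action on $\C^2\setminus\{0\}$.

Let $X$ be an invariant uniformly convex body. Then $0\in\op{int}(X)$. Write $Y=\partial X$, $\lambda=\lambda_0|_Y$ and $\xi=\ker\lambda$. We have $X=\{H\le1\}$, where $H$ is invariant, positively homogeneous of degree two, and has positive definite Hessian away from $0$. The Reeb vector field is $R=i\nabla H$.

\subsection{The quaternionic trivialization}

Let $\nu=(\nu_1,\nu_2)$ be the outward unit normal to $Y$. Define
\[
\tau:TY\longrightarrow\C,\qquad\tau(V)=\nu_1V_2-\nu_2V_1.
\]
This kills $R$, and gives a symplectic trivialization of $\xi\simeq TY/\R R$. It is the quaternionic trivialization of \cite[\S4.1]{ch} for the choice ${\mathbf j}(z_1,z_2)=(-\bar z_2,\bar z_1)$. The formula shows that
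\begin{equation}
\label{eqn:weight}
\tau(\zeta_*V)=\zeta^2\tau(V).
\end{equation}
Let $\rho(\gamma)$ denote the rotation number, in full turns, of the linearized flow along a closed orbit $\gamma$ with respect to $\tau$. We need the following known facts.

\begin{proposition}
\label{prop:known}
Let $X\subset\C^2$ be uniformly convex with $0\in\op{int}(X)$.
\begin{itemize}
\item[\emph{(a)}] If $V(t)\in\xi$ is a nonzero solution of the linearized Reeb flow, then $\frac{d}{dt}\arg\tau(V(t))>0$.
\item[\emph{(b)}] There is a systole $\gamma$ with $1<\rho(\gamma)\le2$, and with $\rho(\gamma)<2$ if it is nondegenerate.
\end{itemize}
\end{proposition}

Part (a) follows from the curvature identity in \cite[\S4.3]{ch}. For (b), see \cite[\S1.3]{ch} and the references there.

\subsection{A normal form near a systole}

Let $E(a,b)=\{\pi|z_1|^2/a+\pi|z_2|^2/b\le1\}$. The orbit $\gamma_0=\{z_2=0\}$ on its boundary has action $a$ and rotation number $1+a/b$.

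\begin{proposition}
\label{prop:normal}
Every invariant convex body is a Hausdorff limit of invariant uniformly convex bodies with the following properties.
\begin{itemize}
\item[\emph{(a)}] There are an invariant systole $\gamma$, of action $a$, and a number $\eta>0$, such that every other closed orbit has action at least $a+\eta$.
\item[\emph{(b)}] For some $b>a$, there is an equivariant diffeomorphism from a tubular neighborhood of $\gamma_0$ in $\partial E(a,b)$ to one of $\gamma$ in $Y$, which takes $\gamma_0$ to $\gamma$ and identifies the contact forms. It identifies the two trivializations $\tau$ up to homotopy.
\end{itemize}
\end{proposition}

\begin{proof}
By smoothing and averaging the defining function, we may start with an invariant uniformly convex body. Let $a$ be its least action, and let $H^*$ be the Legendre transform of $H$. We use Clarke's dual principle \cite{clarke}, \cite[\S1.5]{hz}. It states that every loop $z\in W^{1,2}(\R/\Z,\C^2)$ satisfies
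\begin{equation}
\label{eqn:clarke}
a\int_z\lambda_0\le\int_0^1H^*(-i\dot z)\,dt,
\end{equation}
and that the nonconstant loops giving equality are the translates of the positive multiples of $t\mapsto\gamma(at)$, where $\gamma$ is a systole. The proof now has three steps.

{\em Step 1.\/} We find a systole with
\begin{equation}
\label{eqn:equivariant}
\gamma(t+a/k)=\zeta\gamma(t).
\end{equation}
This is essentially due to Akopyan and Karasev \cite[Thm.\ 2.3]{ak}. Let $z$ be any systole, reparametrized by $\R/\Z$, so that $H^*(-i\dot z)$ is constant. Cut $z$ into $k$ arcs of equal duration. Let $v_j$ be the chord of the $j$th arc, and let $a_j$ be the symplectic area of the loop formed by this arc and the reversed chord. Expanding the vertices in a discrete Fourier series shows that the polygon with sides $v_j$ has symplectic area at most $\frac14\cot(\pi/k)\sum_j|v_j|^2$. Thus for some $j$,
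\[
k\left(a_j+\tfrac14\cot(\pi/k)|v_j|^2\right)\ge\int_z\lambda_0.
\]
Translate the $j$th arc so that its final point is $\zeta$ times its initial point. Its images under the powers of $\zeta$ form a loop whose symplectic area is the left hand side above. This loop has the same integral of $H^*$ as $z$, so it gives equality in \eqref{eqn:clarke}. The corresponding systole has equivariant velocity. Since $\nabla H$ is an equivariant bijection, \eqref{eqn:equivariant} follows.

{\em Step 2.\/} We make $\gamma$ nondegenerate and the only systole. Choose an invariant smooth function $u\ge0$ on $Y$ which vanishes exactly on $\gamma$ and has positive definite normal Hessian there. Extend it homogeneously of degree two, and put $H_s=H-su$ for small $s>0$. The body $\{H_s\le1\}$ is uniformly convex, contains $X$, and still has $\gamma$ as an orbit. So its least action is $a$.

We have $H_s^*\ge H^*$. If equality holds at $y\neq0$, then $u(\nabla H^*(y))=0$, and $\nabla H_s^*(y)=\nabla H^*(y)$. By \eqref{eqn:clarke} for $H$, equality must hold at every value of $-i\dot z$ when $z$ is a systole for $H_s$. Hence $\gamma$ is the only systole for $H_s$.

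Let $M_s\in\op{Sp}(2)$ be the linearized return map of $\gamma$ for $H_s$. Then $M_s^{-1}\partial_sM_s$ is the Hamiltonian matrix of a definite quadratic form, obtained by integrating $-\op{Hess}(u)$ along the linearized flow. If $\op{tr}M_s=2$ and $M_s\ne1$, it follows that $\partial_s\op{tr}M_s\ne0$. Also $M_s$ is not constant on any interval. Thus $\op{tr}M_s\neq2$ for arbitrarily small $s$, and we replace $H$ by such an $H_s$.

Since $\gamma$ is nondegenerate and is the only systole, (a) holds by the Arzel\`a-Ascoli theorem. For the same reason, (a) persists under $C^2$ small perturbations of $\lambda$ which preserve $\gamma$ and its action. By Proposition~\ref{prop:known}(b), we can write $\rho(\gamma)=1+a/b$ with $b>a$.

{\em Step 3.\/} We linearize near $\gamma$. Let $\Lambda(t)\in\op{Sp}(2)$ be the linearized flow along $\gamma$ in the trivialization $\tau$, and put $\Psi(t)=e^{-4\pi it/a}\Lambda(t)$. By \eqref{eqn:weight} and \eqref{eqn:equivariant},
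\[
\Psi(t+a/k)=\Psi(t)\Psi(a/k).
\]
So the path $\Psi|_{[0,a/k]}$ has rotation number $(\rho(\gamma)-2)/k\in(-1/k,0)$. Therefore $\Psi(a/k)=\zeta^{-2}\Lambda(a/k)$ is elliptic, and its conjugacy class in $\op{Sp}(2)$ is determined by $\rho(\gamma)$. The same holds for $\gamma_0$. Choose a conjugacy between the two matrices, and transport it by the two linearized flows. This gives an equivariant symplectic isomorphism $\xi|_{\gamma_0}\simeq\xi|_\gamma$ intertwining those flows. Since $\rho(\gamma_0)=\rho(\gamma)$, it preserves $\tau$ up to homotopy.

By the neighborhood theorem for transverse knots, applied in the quotients, this isomorphism is the derivative on $\xi$ of an equivariant contactomorphism of neighborhoods sending $\gamma_0(t)$ to $\gamma(t)$. The pullback of $\lambda$ is $g\lambda_E$, where $\lambda_E$ is the contact form of the ellipsoid. Along $\gamma_0$ we have $g=1$ and $dg=0$, because the Reeb vector fields agree there. The Hessian of $g$ also vanishes there, because the linearized flows agree. Thus $g-1$ vanishes to third order along $\gamma_0$. Cutting it off invariantly in a small neighborhood of $\gamma_0$ is a $C^2$ small perturbation of $\lambda$. This is realized by a $C^2$ small radial perturbation of $Y$, which preserves uniform convexity and (a), and gives (b).
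\end{proof}

For the rest of this section, $X$ is as in Proposition~\ref{prop:normal}. Near $\gamma$ we use the coordinates $(z_1,z_2)$ of the ellipsoid.

\subsection{An angle function}

\begin{lemma}
\label{lem:angle}
There is a fibration $\theta:Y\setminus\gamma\to\R/\Z$, whose fibers are open disks, such that
\[
d\theta(R)>0,\qquad\theta\circ\zeta=\theta+\frac1k,\qquad\theta=\frac{\arg z_2}{2\pi}\ \text{ near }\gamma.
\]
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:aek}, $\gamma$ bounds a disk-like global surface of section $\Sigma$. Remove a sufficiently thin tube $\{|z_2|<\text{const}\}$ from $Y$. The result is a compact solid torus $N$, which is preserved by the flow and whose boundary is transverse to $\Sigma$. Then $\Sigma\cap N$ is a cross section of the flow on $N$. So there is a map $\theta_1:N\to\R/\Z$ with $d\theta_1(R)>0$, whose cohomology class is the linking number with $\gamma$.

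Both $\gamma$ and $\gamma_0$ have self-linking number $-1$, and the identification in Proposition~\ref{prop:normal}(b) preserves $\tau$ up to homotopy. Hence it preserves Seifert framings. So near $\partial N$ we have $\theta_1=\theta_0+u$, where $\theta_0=\arg z_2/2\pi$ and $u$ is real valued. Interpolate between the two maps by $\theta_0+\beta(|z_2|)u$, where $\beta$ is a cutoff function. Since $|z_2|$ is conserved by the flow, the result still has positive derivative along $R$.

Now average its differential over the powers of $\zeta$. This does not change the cohomology class, or the form near $\gamma$. Let $\theta$ be the primitive which equals $\theta_0$ near $\gamma$. Then $\theta\circ\zeta-\theta$ is constant, and so equals $1/k$. The fibration $\theta$ induces an isomorphism on fundamental groups, so its fibers are connected and simply connected.
\end{proof}

Let $\tilde Y$ be the infinite cyclic cover of $Y\setminus\gamma$, on which $\theta$ is real valued, and put $t=k\theta$. Let $T$ be the lift of $\zeta$ which increases $t$ by $1$. Near $\gamma$, set
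\[
z=e^{-2\pi i\theta}z_1,\qquad I=\pi|z|^2.
\]
Then $(z,t)$ are coordinates on $\tilde Y$ for $I$ slightly less than $a$, and $T(z,t)=(z,t+1)$. In these coordinates we identify $TY/\R R$ with the tangent space $\C$ of a level set of $t$.

\subsection{A positively twisted vector field}

Definition~\ref{def:twisted} makes sense for a nowhere vanishing section of $TY/\R R$, and does not depend on how the Reeb flow is positively reparametrized. Define such a section over $\tilde Y$ by
\[
\tau(e)=-\exp\big(2\pi i(2-k/2)\theta\big).
\]

\begin{lemma}
\label{lem:twist}
The section $e$ has the following properties.
\begin{itemize}
\item[\emph{(a)}] $T_*e=-e$.
\item[\emph{(b)}] It is positively twisted by the Reeb flow.
\item[\emph{(c)}] In the coordinates $(z,t)$, we have $\arg e=-\pi t+u(z,t)$, where $u$ is real valued and $1$-periodic in $t$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Increasing $\theta$ by $1/k$ multiplies $\tau(e)$ by $-\zeta^2$. Now use \eqref{eqn:weight}.

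(b) Since $k\ge4$ and $d\theta(R)>0$, the argument of $\tau(e)$ is nonincreasing along Reeb trajectories. The argument of a transported vector has positive derivative by Proposition~\ref{prop:known}(a).

(c) By (a), the difference $\arg e+\pi t$ is a $T$-invariant circle valued function. We must show that it is null-homotopic on the quotient by $T$. It is enough to check this on the finite cover which is the quotient by $T^k$, that is, on a punctured neighborhood of $\gamma$ in $Y$. There we may replace $\tau$ by the trivialization of the ellipsoid, by Proposition~\ref{prop:normal}(b).

On the ellipsoid, $\nu$ is a positive multiple of $(z_1/a,z_2/b)$. The tangent plane to a level set of $\theta$ is spanned by $(iz_1,0)$ and $(z_1,-cz_2)$ for some $c>0$. Their images under $\tau$ are positive multiples of $-iz_1z_2$ and $-z_1z_2$, respectively. So on this plane, $\tau$ is homotopic to
\[
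-e^{2\pi i\theta}dz_1=-e^{4\pi i\theta}dz.
\]
For the latter trivialization, the formula defining $e$ gives $dz(e)=e^{-\pi ik\theta}=e^{-\pi it}$, as required.
\end{proof}

\section{From disk maps to ball embeddings}
\label{sec:embedding}

We keep the notation of \S\ref{sec:reeb}, with $X$ as in Proposition~\ref{prop:normal}.

\subsection{Rounding the boundary near the systole}

To apply Theorem~\ref{thm:disk}, we need a return map which is the identity near the boundary. Near $\gamma$, the hypersurface is given by $\pi|z_2|^2=b(1-I/a)$. Fix a small $\delta>0$. On $I\ge a-\delta$, replace the right hand side by a smooth convex function $f(I)$, defined on an interval $[a-\delta,a']$, such that
\[
f(I)=b(1-I/a)\ \text{ near }a-\delta,\qquad f(I)=a'-I\ \text{ near }a'.
\]
This is possible because $b>a$. We have $-b/a\le f'\le-1$ and $a<a'<a+\delta b/a$. Take $\delta$ small enough that $a'<a+\eta$.

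The identification in Proposition~\ref{prop:normal}(b) extends homogeneously to cones, preserving $\lambda_0$. So this modification defines an invariant star-shaped domain $X'$, with smooth boundary $Y'$, such that
\begin{equation}
\label{eqn:close}
X'\subset(1+O(\delta))X.
\end{equation}
We do not need $X'$ to be convex. Let $\gamma'\subset Y'$ be the orbit $\{z_2=0\}$ in these coordinates. The fibration $\theta$, the map $T$, and the coordinates $(z,t)$ carry over to $Y'\setminus\gamma'$ and its cyclic cover. Extend $f$ to $I\le a-\delta$ by $b(1-I/a)$. In the coordinates $(z,t)$,
\begin{equation}
\label{eqn:form}
\omega|_{Y'}=\omega_{\C}+\tfrac1k\,d\big(I+f(I)\big)\wedge dt,
\end{equation}
where $\omega_\C$ is the area form in $z$. So the Reeb flow, parametrized by $t$, rotates $z$ with angular velocity
\[
\Omega=-\tfrac{2\pi}{k}\big(1+f'(I)\big)\ge0.
\]
This is constant for $I\le a-\delta$, and zero for $I$ near $a'$.

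\begin{lemma}
\label{lem:extend}
On the cyclic cover of $Y'\setminus\gamma'$ there is a positively twisted section $e'$ with $T_*e'=-e'$, which equals $e^{-\pi it}$ for $I$ near $a'$.
\end{lemma}

\begin{proof}
Outside the tube $\{I\ge a-2\delta\}$, take $e'=e$.

For $a-2\delta\le I\le a-\delta$ the flow is a rigid rotation. There a section is positively twisted exactly when the derivative of its argument along the flow is less than $\Omega$. This holds for the argument $-\pi t+u$ in Lemma~\ref{lem:twist}(c), and also for $-\pi t$. Since $I$ is conserved, it holds for $-\pi t+\beta(I)u$, where $\beta$ is any cutoff function. Interpolating the lengths as well, we arrange that $e'=e^{-\pi it}$ near $I=a-\delta$.

For $I\ge a-\delta$, write $z=se^{i\varphi}$ and regard $\Omega$ as a function of $s$. Its derivative vanishes near both ends of this region. Choose a smooth function $\ell(s)\ge1$, equal to $1$ near both ends, with $\pi\ell>s|\Omega'(s)|$. Let $e'$ be the vector whose coordinates in the frame $(e^{i\varphi},i\ell e^{i\varphi})$ are
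\[
\big(\cos(-\pi t-\varphi),\ \sin(-\pi t-\varphi)\big).
\]
This equals $e^{-\pi it}$ where $\ell=1$, and it changes sign under $T$. Along a trajectory, its angle in this frame has derivative $-\pi-\Omega\le-\pi$. The coordinates of a transported vector satisfy $\dot x_1=0$ and $\dot x_2=s\Omega'(s)x_1/\ell$. So its angle has derivative at least $-s|\Omega'(s)|/\ell>-\pi$. Thus $e'$ is positively twisted.
\end{proof}

\subsection{The return map}

The page $\{t=0\}$ is an open disk on which $\omega$ is an area form. By Stokes' theorem its area is $a'$. Let $D=\{\pi|z|^2\le a'\}$. By Moser's argument, there is an area-preserving identification of the page with $\op{int}(D)$ which agrees with the coordinate $z$ near the boundary.

Define $\psi:D\to D$ by flowing from $t=0$ to $t=1$ and then applying $T^{-1}$. This map is area-preserving and is the identity near $\partial D$. The first return map of the page in $Y'$ is $\psi^k$.

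\begin{lemma}
\label{lem:hypotheses}
The map $\psi$ is the endpoint of an isotopy satisfying the hypotheses of Theorem~\ref{thm:disk}.
\end{lemma}

\begin{proof}
By Smale's theorem \cite{smale} and Moser's argument, $\psi$ is the endpoint of an area-preserving isotopy $\psi_t$ supported in $\op{int}(D)$. Identify the region $\{0\le t\le1\}$ of the cyclic cover with $\op{int}(D)\times[0,1]$, by sending the trajectory starting at $z$ to $t\mapsto(\psi_t(z),t)$. This preserves the area forms on the pages, and agrees with our coordinates near $\partial D$. It identifies $T$ with the map $(z,0)\mapsto(z,1)$. Hence Lemma~\ref{lem:extend} gives hypothesis (i).

Let $\mc{T}(z)$ be the Reeb time needed to flow from $t=0$ to $t=1$. Since $T$ preserves the contact form, $\psi^*\lambda-\lambda=d\mc{T}$ on the page. Near the boundary, $\mc{T}=a'/k$. So a fixed point $z$ has action
\[
\sigma(z)=\mc{T}(z)-a'/k.
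\]
The trajectory through a fixed point closes up in $Y'$ after time $k\mc{T}(z)$. If it lies outside the modified region, then it is an orbit of $Y$ other than $\gamma$, and so $k\mc{T}(z)\ge a+\eta>a'$. In the modified region, integrating $\lambda$ along a trajectory gives $k\mc{T}=f(I)-If'(I)$. This is nonincreasing in $I$ because $f$ is convex, and it equals $a'$ at $I=a'$. In both cases $\sigma(z)\ge0$, which is hypothesis (ii).
\end{proof}

\subsection{Constructing the ball}

We use the following form of the theorem of Gromov and McDuff.

\begin{theorem}[{\cite[Thm.\ 9.4.2]{ms}}]
\label{thm:gm}
Let $M$ be a connected symplectic four-manifold containing no symplectic sphere of self-intersection $-1$. Let $V\subset\R^4$ be compact and star-shaped, let $W\subset M$ be compact, and let $F:M\setminus W\to\R^4\setminus V$ be a symplectomorphism identifying the ends at infinity. Then for every open neighborhood $U$ of $W$, there is a symplectomorphism $M\to\R^4$ which agrees with $F$ outside $U$.
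\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}.]
By Theorem~\ref{thm:aek}, it is enough to prove that $c_{\op{Gr}}(X)\ge c_{\op{EHZ}}(X)$. By continuity we may assume that $X$ is as in Proposition~\ref{prop:normal}, so that $c_{\op{EHZ}}(X)=a$. The rest of the argument follows the construction in \cite{edtmair}.

{\em Step 1.\/} By Lemma~\ref{lem:hypotheses} and Theorem~\ref{thm:disk}, the map $\psi$ is generated by a Hamiltonian $G\le\epsilon$ with compact support in $(0,1)\times D'$, where $D'$ does not depend on $\epsilon$. Extend $G$ to be $1$-periodic in time, and take $\epsilon$ so small that $k\epsilon<a'-\op{area}(D')$. Writing $\theta=\arg z_2/2\pi$, define
\[
X''=\left\{(z_1,z_2)\in D\times\C\;\Big|\;\pi|z_2|^2\le a'-\pi|z_1|^2-kG_{k\theta}\big(e^{-2\pi i\theta}z_1\big)\right\}.
\]
The right hand side of the inequality is positive for $z_1\in\op{int}(D)$, and $G$ vanishes near $\partial D$. So $X''$ is a compact domain with smooth boundary, which deformation retracts onto $D\times\{0\}$. It agrees with $B(a')$ near the circle $\gamma''=\partial D\times\{0\}$. Since $G\le\epsilon$,
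\begin{equation}
\label{eqn:ball}
B(a'-k\epsilon)\subset X''.
\end{equation}

{\em Step 2.\/} On $\partial X''\setminus\gamma''$, use the coordinates $z=e^{-2\pi i\theta}z_1\in\op{int}(D)$ and $t=k\theta\in\R/k\Z$. As in \eqref{eqn:form}, the symplectic form restricts to $\omega_\C-dG\wedge dt$. So the characteristics are the trajectories of $G$, and the first return map of the page $\{t=0\}$ is $\psi^k$.

Both $Y'$ and $\partial X''$ now have a page identified with $\op{int}(D)$, and their first return maps agree. Extend the identification of the pages along the characteristics, preserving $t$. This gives a diffeomorphism $Y'\setminus\gamma'\to\partial X''\setminus\gamma''$ which identifies the restrictions of $\omega$. Near $\gamma'$ it is the identity in the coordinates $(z_1,z_2)$. Hence it extends to a diffeomorphism $Y'\to\partial X''$, which identifies the restrictions of $\omega$ and preserves the boundary orientations.

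{\em Step 3.\/} By the neighborhood theorem for hypersurfaces, this diffeomorphism extends to a symplectomorphism of neighborhoods, taking the inside of $Y'$ to the inside of $\partial X''$. We can therefore form a symplectic manifold
\[
M=X''\cup\big(\C^2\setminus\op{int}(X')\big).
\]
It deformation retracts onto $X''$, so $H_2(M)=0$. By Theorem~\ref{thm:gm}, the domain $X''$ embeds symplectically in any given neighborhood of $X'$. By \eqref{eqn:close} and \eqref{eqn:ball},
\[
(1+O(\delta))\,c_{\op{Gr}}(X)\ge a'-k\epsilon>a-k\epsilon.
\]
Let $\epsilon\to0$, and then let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:volume}.]
Inequality \eqref{eqn:viterbo} follows from Theorem~\ref{thm:main}, since $B(r)$ has volume $r^2/2$. Equality holds if $X$ is symplectomorphic to a ball.

Conversely, suppose that $X$ is uniformly convex and that equality holds. The union of the systoles is a closed invariant subset of $\partial X$. Suppose it is not all of $\partial X$. Push the boundary inward by a $C^\infty$ small invariant perturbation, with fixed compact support disjoint from the systoles. By the Arzel\`a-Ascoli theorem, a small enough perturbation creates no orbit of smaller action. It decreases the volume, contradicting \eqref{eqn:viterbo}. So every point of $\partial X$ lies on a systole, and $X$ is symplectomorphic to a ball by \cite[Prop.\ 4.3]{abhs}.
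\end{proof}

\appendix

\section{Action minimizing paths}
\label{app}

Let $K(t,P,Q)$ be a smooth Hamiltonian on $[0,1]\times\R^2$ which satisfies \eqref{eqn:tonelli} and generates an isotopy $\Phi_t$ of all of $\R^2$. Its Legendre transform $L$ is smooth, with $L_{vv}>0$ and
\begin{equation}
\label{eqn:coercive}
L(t,v,Q)\ge\tfrac12(v^2-Q^2)-C.
\end{equation}
For $0\le t_0<t_1\le1$, let $\mc{S}(t_0,Q_0;t_1,Q_1)$ be the infimum of the Lagrangian action over absolutely continuous paths with $Q(t_0)=Q_0$ and $Q(t_1)=Q_1$. The following facts are classical; see \cite{bgh} for the theorems of Tonelli used in the proof.

\begin{proposition}
\label{prop:facts}
In this setting:
\begin{itemize}
\item[\emph{(a)}] The infimum $\mc{S}$ is attained. So is the infimum over paths on $[0,1]$ with $Q(1)=-Q(0)$. Every minimizer is the $Q$ component of a trajectory of $\Phi_t$.
\item[\emph{(b)}] If the endpoints and the mean velocity $(Q_1-Q_0)/(t_1-t_0)$ are bounded, then the minimizing trajectories stay in a bounded subset of $\R^2$.
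\item[\emph{(c)}] The function $\mc{S}$ is locally Lipschitz. Each of its partial derivatives, where it exists, is given in terms of any minimizer by
\[
\mc{S}_{Q_0}=-P(t_0),\quad\mc{S}_{Q_1}=P(t_1),\quad\mc{S}_{t_0}=K|_{t=t_0},\quad\mc{S}_{t_1}=-K|_{t=t_1}.
\]
\item[\emph{(d)}] Under the bounds in (b), the function $\mc{S}$ is smooth when $t_1-t_0$ is sufficiently small.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Wirtinger's inequality $\int\dot u^2\ge\pi^2\int u^2$ holds for paths on $[0,1]$ with $u(1)=-u(0)$. It also holds for paths vanishing at both ends of an interval of length at most $1$. So by \eqref{eqn:coercive}, the action is coercive on $W^{1,2}$ in both problems. It is weakly lower semicontinuous since $L$ is convex in $v$, so minimizers exist. By Tonelli's partial regularity theorem, the derivative of a minimizer is continuous with values in $[-\infty,\infty]$, and the Euler-Lagrange equation holds where the derivative is finite. Since the trajectories of $\Phi_t$ exist for all $t\in[0,1]$, the derivative is finite everywhere.

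(b) Comparison with a linear path bounds the action from above. By coercivity this bounds $\int\dot Q^2$, and hence $Q$. At some time the velocity equals the mean velocity, so the momentum is bounded at that time. Applying the flow bounds the whole trajectory.

(c) Adjust a minimizer to nearby endpoint data by an affine change of time and the addition of an affine function. The action of the adjusted path is a smooth function of the data, which touches $\mc{S}$ from above. By (b), these functions have locally uniform derivative bounds. Their differentials at the touching points are given by the first variation formula.

(d) By (b), the initial momenta of minimizers lie in a bounded interval. On a slightly larger interval,
\[
\frac{\partial Q(t_1)}{\partial P(t_0)}=(t_1-t_0)K_{PP}+O\big((t_1-t_0)^2\big)>0
\]
when $t_1-t_0$ is small. So the minimizer is unique, and depends smoothly on the data by the implicit function theorem.
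\end{proof}

\end{document}
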